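\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{open*}{Open question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{A Frobenius Approach to Depth-Four Identity Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Derandomizing identity testing for a sum of $k$ products of sparse
  polynomials is a long-standing problem, even for $k=2$. The known
  polynomial or quasi-polynomial time algorithms restrict the number
  of distinct factors, their degrees or their shape.

  In this paper, we remove all of these restrictions over fields of
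  fixed positive characteristic. For depth-four circuits of top fan-in
  $k$ whose other parameters are at most $N$, we construct a hitting
  set of size $N^{O(pk^2\log^2N)}$ in characteristic $p$. This is
  quasi-polynomial for fixed $p$ and polylogarithmic $k$.

  More generally, we construct substitutions which preserve the
  transcendence degree of products of sparse polynomials, with no
  separability assumption. The proof combines valuations with the
  sparsity of powers in small characteristic. It does not use a
  Sylvester--Gallai rank bound.
\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) asks whether an arithmetic circuit
computes the zero polynomial. An efficient deterministic algorithm
would imply circuit lower bounds~\cite{HS80,KI04}, and the blackbox
version of the problem essentially reduces to circuits of depth
four~\cite{AV08}. These circuits compute polynomials of the form
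\begin{equation}\label{eq:sps}
  F=\sum_{i=1}^k a_i\prod_{j=1}^m f_j^{\alpha_{i,j}},
\end{equation}
where the $f_j\in\F[X_1,\ldots,X_n]$ have degree at most $d$ and are
\emph{$t$-sparse}, that is, have at most $t$ monomials. The integer
$k$ is the \emph{top fan-in}.

Grenet, Koiran, Portier and Strozecki~\cite{GKPS11} studied univariate
polynomials of this form in connection with the real
$\tau$-conjecture. Koiran, Portier and Tavenas~\cite{KPT15} then used
the Wronskian to bound their number of real roots. They obtained a
hitting set of size $t^{O(mk^2)}$, and a whitebox algorithm with a
similar dependence on $k$, $m$ and $t$. These bounds are exponential
in the number $m$ of distinct factors. For a polynomial of the
form~(\ref{eq:sps}) with bounded top fan-in, removing this exponential
is exactly the PIT problem for $\Sigma^{[k]}\Pi\Sigma\Pi$ circuits.

Other work allows $m$ to be large and restricts the factors. For
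constant $k$, there are polynomial size hitting sets when the $f_j$
are affine~\cite{SS12}, when the circuit is multilinear~\cite{SV18},
and, in characteristic zero, when $k=3$ and $d$ is
constant~\cite{PS21,GOS25}. Dutta, Dwivedi and Saxena~\cite{DDS21}
gave quasi-polynomial hitting sets, in zero or large characteristic,
when $d$ is constant or the $f_j$ are sums of univariate polynomials.
For arbitrary sparse factors, the best bounds that we know are the
subexponential ones which follow from lower bounds for constant depth
circuits~\cite{LST21}. The case $k=2$ already contains the problem of
verifying a sparse factorization, raised by von zur Gathen and
Kaltofen in 1985~\cite{GK85}. Recent solutions of this case assume
that the individual degrees are bounded~\cite{BV25,CS26}.

In this article we allow any number of arbitrary sparse factors, over
a field of characteristic $p>0$. If $n$, $m$, $t$, $d$ and $\deg F$
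are at most $N$, we construct a hitting set of size
\[ N^{O(pk^2\log^2N)} \]
for the polynomials~(\ref{eq:sps}). Thus PIT for depth-four circuits
of bounded, or even polylogarithmic, top fan-in can be done in
deterministic quasi-polynomial time over $\F_2$, and over every field
of fixed positive characteristic. The restriction on the
characteristic is essential to our proof. Over $\Z$ we only obtain a
hitting set for the polynomials which remain nonzero modulo a small
prime, and we prove nothing new about real roots.

Our hitting set comes from substitutions which preserve the
transcendence degree of the products in~(\ref{eq:sps}). Such
\emph{faithful} substitutions were introduced by Beecken, Mittmann and
Saxena~\cite{BMS13}, from whom we also take the idea of keeping $k$
variables alive. They were constructed with the Jacobian for sparse
polynomials~\cite{BMS13} and for products of affine
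forms~\cite{ASSS16}. The Jacobian criterion fails in small
characteristic, and the replacements in~\cite{PSS18,ChS23} are
efficient only when the inseparable degree is bounded.

We now describe the tools. Let $q$ be a power of $p$. It is well known
that in characteristic $p$ the power $f^{q-1}$ of a $t$-sparse
polynomial has at most $t^{(p-1)\log_pq}$ monomials. Since
$1/f=f^{q-1}/f^q$, the rational function $1/f$ is a short sum of
monomials whose coefficients are rational functions of the $q$-th
powers of the variables. We show that a similar property holds for
certain rational functions attached to a system of $k$ sparse
equations. We then show that, along the image of a suitable monomial
map, the order of such a function is a multiple of $q$. When $q$ is
larger than the degrees involved, this rules out poles. Finally, a
valuation argument reduces the study of $k$ long products to the study
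of $k$ factors at a time. The decomposition of a function according to
its exponents modulo $q$ is classical; it was used in algebraic
complexity by Andrews~\cite{And20}. Degrees are controlled by the
following theorem of Perron, which holds over every field
(see~\cite{Plo05}).

\begin{lemma}[Perron]\label{lem:perron}
  Let $P_1,\ldots,P_{n+1}$ be nonconstant polynomials in $n$
  variables. There is a nonzero polynomial $\Psi$ of degree at most
  $\prod_i\deg P_i$ such that $\Psi(P_1,\ldots,P_{n+1})=0$.
\end{lemma}

Section~\ref{sec:poles} contains the two general results,
Theorems~\ref{thm:nopole} and~\ref{thm:form}. In
Section~\ref{sec:applications} we apply them to products of sparse
polynomials, and obtain the faithful substitutions of
Theorem~\ref{thm:faithful}. The hitting sets and a test for algebraic
independence are derived in Section~\ref{sec:pit}. The proof of
Theorem~\ref{thm:form} is postponed to Section~\ref{sec:form}.
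Section~\ref{sec:limits} explains why the method stops at small
characteristic.

\section{Exponents modulo $q$ as an obstruction to poles}\label{sec:poles}

Throughout the paper, $\F$ is a field of characteristic $p>0$ and
$q=p^e$ with $e\geq1$. In this section $L$ is any field containing
$\F$, and $x=(x_1,\ldots,x_\nu)$ is a tuple of variables. We put
\[ K=L(x_1,\ldots,x_\nu),\qquad K_0=L(x_1^q,\ldots,x_\nu^q). \]
The monomials $x^\mu$ with $0\leq\mu_i<q$ form a basis of $K$ over
$K_0$. For a finite set $S\subseteq\N^\nu$, let
\[ V_S=\sum_{\mu\in S}x^\mu K_0\subseteq K. \]
The \emph{$x$-support} of a polynomial in $x$ and other variables is
the set of those $\mu$ for which $x^\mu$ has a nonzero coefficient.

We will substitute for $x_i$ a monomial $s^{u_i}$ in new variables
$s=(s_1,\ldots,s_r)$, where $u_i\in\N^r$. This substitution, written
$x=s^u$, sends $x^\mu$ to $s^{u(\mu)}$ with $u(\mu)=\sum_i\mu_iu_i$.

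\begin{definition}
  We say that $u$ \emph{separates} $S$ if, for all $\mu,\mu'\in S$,
  \[ \mu\not\equiv\mu'\pmod q\quad\Longrightarrow\quad
     u(\mu)\not\equiv u(\mu')\pmod q. \]
\end{definition}

To measure vanishing along the image of $s\mapsto s^u$, take further
variables $\xi=(\xi_1,\ldots,\xi_\nu)$ and $\delta$. The elements
$s^{u_i}+\delta\xi_i$ are algebraically independent over $L$, so there
is an embedding
\[ \iota:K\longrightarrow L(s,\xi)(\delta),\qquad
   x_i\longmapsto s^{u_i}+\delta\xi_i. \]
For $R\in K$, we denote by $v(R)$ the order of $\iota(R)$ at
$\delta=0$, with $v(0)=+\infty$. This is a valuation on $K$, trivial
on $L$.

\begin{lemma}\label{lem:order}
  If $h\in L[x]$ is nonzero, then $0\leq v(h)\leq\deg h$. Moreover,
  $v(h)>0$ if and only if $h(s^u)=0$.
\end{lemma}

\begin{proof}
  The element $\iota(h)$ is a nonzero polynomial in $\delta$ of degree
  at most $\deg h$, and its constant term is $h(s^u)$.
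\end{proof}

\begin{lemma}\label{lem:multiple}
  If $u$ separates $S$, then $v(R)$ is a multiple of $q$ for every
  nonzero $R\in V_S$.
\end{lemma}

\begin{proof}
  Write $R=\sum_\mu x^\mu R_\mu$, where the $\mu$ are elements of $S$
  which are pairwise incongruent modulo $q$, and the $R_\mu\in K_0$
  are nonzero. We have $\iota(x_i^q)=s^{qu_i}+\delta^q\xi_i^q$. Hence
  $\iota(R_\mu)$ is a rational function of $\delta^q$ over the field
  $L_0=L(s_1^q,\ldots,s_r^q,\xi_1^q,\ldots,\xi_\nu^q)$. Its order is
  therefore a multiple of $q$, and its lowest coefficient $c_\mu$
  belongs to $L_0$.

  Let $a$ be the least of the $v(R_\mu)$. Since
  $\iota(x^\mu)=s^{u(\mu)}+O(\delta)$, the coefficient of $\delta^a$
  in $\iota(R)$ is
  \[ \sum_{\mu\,:\,v(R_\mu)=a}s^{u(\mu)}c_\mu. \]
  The vectors $u(\mu)$ are pairwise incongruent modulo $q$, so the
  monomials $s^{u(\mu)}$ are linearly independent over $L_0$. The sum
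  is thus nonzero, and $v(R)=a$.
\end{proof}

The next theorem extends this obstruction from rational functions to
algebraic functions. We use a linear form instead of the trace so that
inseparable extensions are covered.

\begin{theorem}\label{thm:nopole}
  Suppose that $u$ separates $S$. Let $E$ be a finite extension of
  $K$, and let $\rho\in E$ satisfy the following two conditions.
  \begin{enumerate}
  \item There is a nonzero polynomial $\chi\in L[x][Y]$, of total
    degree less than $q$ in $x$, such that $\chi(\rho)=0$.
  \item There is a $K$-linear map $\lambda:E\to K$ such that
    $\lambda(1)\neq0$ and $\lambda(\rho^j)\in V_S$ for all $j\geq0$.
  \end{enumerate}
  Then $w(\rho)\geq0$ for every extension $w:E^*\to\mathbb{Q}$ of $v$.
\end{theorem}

\begin{proof}
  Let $R_j=\lambda(\rho^j)$. Write $\chi=\sum_{i=0}^\ell\chi_iY^i$
  with $\chi_\ell\neq0$; necessarily $\ell\geq1$. Applying $\lambda$
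  to $\rho^j\chi(\rho)=0$ gives the recurrence
  \begin{equation}\label{eq:rec}
    \chi_\ell R_{j+\ell}=-\sum_{i<\ell}\chi_iR_{j+i}\qquad(j\geq0).
  \end{equation}
  Let $a=\min_{j<\ell}v(R_j)$. This is finite because $R_0\neq0$, and
  it is a multiple of $q$ by Lemma~\ref{lem:multiple}.

  We claim that $v(R_j)\geq a$ for all $j$. Suppose that this holds
  for the indices smaller than $j+\ell$. By Lemma~\ref{lem:order} we
  have $v(\chi_i)\geq0$ and $v(\chi_\ell)<q$, so~(\ref{eq:rec}) gives
  $v(R_{j+\ell})>a-q$. By Lemma~\ref{lem:multiple}, $v(R_{j+\ell})$ is
  infinite or a multiple of $q$. It is therefore at least $a$, which
  proves the claim.

  Now let $\ell'=[K(\rho):K]$, and consider the $K$-linear map
  \[ K(\rho)\longrightarrow K^{\ell'},\qquad
     b\longmapsto\bigl(\lambda(b\rho^i)\bigr)_{0\leq i<\ell'}. \]
  If a nonzero $b$ were in its kernel, $\lambda$ would vanish on
  $bK(\rho)=K(\rho)$, which contradicts $\lambda(1)\neq0$. So the map
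  is bijective. Let $b_0,\ldots,b_{\ell'-1}$ be the preimages of the
  standard basis vectors. Then $\rho^j=\sum_iR_{j+i}b_i$, and the
  claim gives
  \[ j\,w(\rho)\geq a+\min_iw(b_i)\qquad\text{for all }j\geq1. \]
  Hence $w(\rho)\geq0$.
\end{proof}

Note that the degree of $\chi$ in $Y$ plays no role. The following
theorem provides the linear form $\lambda$. It will be proved in
Section~\ref{sec:form}.

\begin{theorem}\label{thm:form}
  Let $\eta=(\eta_1,\ldots,\eta_\kappa)$ be algebraically independent
  over $\F(x)$, and let
  $h_1,\ldots,h_\kappa\in\F[x][Y_1^{\pm1},Y_2,\ldots,Y_\kappa]$.
  Suppose that the elements $z_l=h_l(x,\eta)$ are also algebraically
  independent over $\F(x)$. Put
  \[ L=\F(z_1,\ldots,z_\kappa),\qquad K=L(x),\qquad E=\F(x,\eta). \]
  Let $S$ contain the $x$-support of the polynomial
  \[ U=\prod_{l=1}^\kappa(h_l-z_l)^{q-1}
       \in L[x][Y_1^{\pm1},Y_2,\ldots,Y_\kappa]. \]
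  Then $E$ is a finite extension of $K$, and there is a $K$-linear map
  $\lambda:E\to K$ such that $\lambda(1)\neq0$ and
  $\lambda(\eta_1^j)\in V_S$ for all $j\geq0$.
\end{theorem}

\section{Applications}\label{sec:applications}

A product of many sparse polynomials is not sparse, so
Theorem~\ref{thm:form} gives no useful bound when it is applied
directly to the products in~(\ref{eq:sps}). We show in this section
that it is enough to apply it to $k$ of their factors at a time.

\subsection{Support of a power}

For a finite set $A\subseteq\N^\nu$ containing $0$, define
\[ A^{(q)}=\Bigl\{\,\sum_{i=0}^{e-1}p^i(\mu_{i,1}+\cdots+\mu_{i,p-1})
   \ :\ \mu_{i,1},\ldots,\mu_{i,p-1}\in A\Bigr\}. \]
This set has at most $|A|^{(p-1)e}$ elements.

\begin{lemma}\label{lem:power}
  If the $x$-support of $g$ is contained in $A$ and $0\leq\beta<q$,
  then the $x$-support of $g^\beta$ is contained in $A^{(q)}$.
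\end{lemma}

\begin{proof}
  Write $\beta=\sum_{i<e}\beta_ip^i$ in base $p$. Then
  $g^\beta=\prod_{i<e}(g^{p^i})^{\beta_i}$, and in characteristic $p$
  the $x$-support of $g^{p^i}$ is contained in
  $\{p^i\mu:\mu\in A\}$. The result follows since $\beta_i\leq p-1$
  and $0\in A$.
\end{proof}

\subsection{Products of sparse polynomials}

A \emph{product} of nonzero polynomials $f_1,\ldots,f_m$ will mean a
polynomial $c\prod_jf_j^{\alpha_j}$ with $c\in\F$ and $\alpha_j\in\N$.

We recall a standard fact about valuations (see,
e.g.,~\cite{EP05}). Let $v$ be a valuation on a field $M$, and let
$z_1,\ldots,z_\kappa$ be algebraically independent over $M$. The
\emph{Gauss extension} of $v$ to $M(z)$ assigns to
$\sum_\beta c_\beta z^\beta$ the value $\min_\beta v(c_\beta)$. For
this extension, the residues $\bar z_l$ are algebraically independent
over the residue field of $v$. Conversely, suppose that in a valued
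extension of $M$ some elements $z_l$ of value $0$ have algebraically
independent residues over the residue field of $v$. Then they are
algebraically independent over $M$, and the valuation on $M(z)$ is the
Gauss extension.

\begin{theorem}\label{thm:products}
  Let $f_1,\ldots,f_m\in\F[x,y]$ be nonzero polynomials of degree at
  most $d$, where $y=(y_1,\ldots,y_\kappa)$. Let
  $T_1,\ldots,T_\kappa$ be products of the $f_j$ which are
  algebraically independent over $\F(x)$. Let $A_j$ be the $x$-support
  of $f_j$ together with $0$. Suppose that $q>d^\kappa$, and that $u$
  separates the sumset
  \[ S_J=\sum_{j\in J}A_j^{(q)} \]
  for every set $J\subseteq\{1,\ldots,m\}$ of size $\kappa$. Then
  $T_1(s^u,y),\ldots,T_\kappa(s^u,y)$ are algebraically independent
  over $\F$.
\end{theorem}

\begin{proof}
  Let $v$ be the valuation of Section~\ref{sec:poles} on $\F(x)$, and
  let $\mathfrak r$ be its residue field. Take the Gauss extension of
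  $v$ to $\F(x)(T_1,\ldots,T_\kappa)$. The field $\F(x,y)$ is
  algebraic over this field. We can therefore extend the valuation to
  a valuation $w$, with rational values, on an algebraic closure
  $\Omega$ of $\F(x,y)$. By construction $w(T_l)=0$, and the residues
  $\bar T_l$ are algebraically independent over $\mathfrak r$. The
  main point is that
  \begin{equation}\label{eq:integral}
    w(y_l)\geq0\qquad\text{for }l=1,\ldots,\kappa.
  \end{equation}

  Let us first check that~(\ref{eq:integral}) implies the theorem. It
  allows us to take residues of all the variables, which gives
  $\bar T_l=T_l(\bar x,\bar y)$. Suppose that
  $Q(T_1(s^u,y),\ldots,T_\kappa(s^u,y))=0$ for a polynomial $Q$ over
  $\F$. Write $Q(T_1,\ldots,T_\kappa)=\sum_\beta Q_\beta(x)y^\beta$.
  Then $Q_\beta(s^u)=0$ for all $\beta$, so $Q_\beta(\bar x)=0$ by
  Lemma~\ref{lem:order}. Hence $Q(\bar T_1,\ldots,\bar T_\kappa)=0$,
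  and therefore $Q=0$.

  To prove~(\ref{eq:integral}), suppose on the contrary that, say,
  $w(y_1)<0$.

  \medskip\noindent\emph{Choice of $\kappa$ factors.}
  Let $c\geq1$ be an integer such that
  \[ b=-c\,w(y_1)\qquad\text{and}\qquad a_j=-c\,w(f_j)\quad(1\leq j\leq m) \]
  are all integers. Note that $b\geq1$. Choose $\rho\in\Omega$ with
  $\rho^b=y_1$, so that $w(\rho)=-1/c$. The elements
  \[ z_j=f_j\,\rho^{-a_j} \]
  have value $0$. Write $T_l=c_l\prod_jf_j^{\alpha_{l,j}}$ with
  $c_l\in\F^*$. The equality $w(T_l)=0$ means that
  $\sum_j\alpha_{l,j}a_j=0$. Thus
  \[ T_l=c_l\prod_jz_j^{\alpha_{l,j}},\qquad
     \bar T_l=c_l\prod_j\bar z_j^{\,\alpha_{l,j}}. \]
  It follows that $\mathfrak r(\bar z_1,\ldots,\bar z_m)$ has
  transcendence degree at least $\kappa$ over $\mathfrak r$. After
  renumbering the $f_j$, we may assume that
  $\bar z_1,\ldots,\bar z_\kappa$ are algebraically independent over
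  $\mathfrak r$. In particular $f_1,\ldots,f_\kappa$ are nonconstant,
  since $z_j=f_j$ when $f_j$ is constant.

  The elements $z_1,\ldots,z_\kappa$ are then algebraically
  independent over $\F(x)$, and $w$ restricts to the Gauss extension
  of $v$ on $\F(x)(z_1,\ldots,z_\kappa)$. Put
  $L=\F(z_1,\ldots,z_\kappa)$, so that this field is $K=L(x)$. The
  valuation of Section~\ref{sec:poles} on $L(x)$ also takes the value
  $\min_\beta v(c_\beta)$ at $\sum_\beta c_\beta(x)z^\beta$, because
  the monomials $z^\beta$ are linearly independent over $\F(s,\xi)$.
  So it coincides with the restriction of $w$ to $K$. We now verify
  the two conditions of Theorem~\ref{thm:nopole} for $\rho$.

  \medskip\noindent\emph{The polynomial $\chi$.}
  Apply Lemma~\ref{lem:perron} to the $\nu+\kappa+1$ polynomials
  $x_1,\ldots,x_\nu$, $f_1,\ldots,f_\kappa$, $y_1$. We obtain a
  nonzero polynomial $\Psi$ over $\F$, of degree at most $d^\kappa<q$,
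  with $\Psi(x,f_1,\ldots,f_\kappa,y_1)=0$. The Laurent polynomial
  \[ \chi(Y)=\Psi\bigl(x,\ z_1Y^{a_1},\ldots,z_\kappa Y^{a_\kappa},\ Y^b\bigr)
     \in L[x][Y^{\pm1}] \]
  vanishes at $\rho$ and has degree less than $q$ in $x$. Since
  $b\neq0$, distinct monomials of $\Psi$ give distinct monomials in
  $x$, $z$ and $Y$. Hence $\chi\neq0$. Multiplying $\chi$ by a power
  of $Y$ gives condition~1.

  \medskip\noindent\emph{The linear form $\lambda$.}
  The tuple $\eta=(\rho,y_2,\ldots,y_\kappa)$ is algebraically
  independent over $\F(x)$. For $l\leq\kappa$ we have
  $z_l=h_l(x,\eta)$, where
  \[ h_l=Y_1^{-a_l}f_l(x,Y_1^b,Y_2,\ldots,Y_\kappa). \]
  The $x$-support of $h_l-z_l$ is contained in $A_l$. By
  Lemma~\ref{lem:power}, the $x$-support of
  $\prod_l(h_l-z_l)^{q-1}$ is contained in $S_J$ with
  $J=\{1,\ldots,\kappa\}$. So Theorem~\ref{thm:form} gives condition~2
  for $S=S_J$ and $E=\F(x,\eta)$.

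  \medskip
  Since $u$ separates $S_J$, Theorem~\ref{thm:nopole} gives
  $w(\rho)\geq0$. This contradicts $w(\rho)=-1/c$, and
  proves~(\ref{eq:integral}).
\end{proof}

It remains to find a separating $u$ without knowing the supports. As
in sparse identity testing~\cite{KS01}, we use a small family of
hash functions. Given positive integers $n,m,t,d,k$, let $q=p^e$ be
the least power of $p$ larger than $d^k$, and let $r$ be the least
integer such that
\begin{equation}\label{eq:r}
  p^r\ \geq\ n\,m^k\,(t+1)^{2k(p-1)e}.
\end{equation}
Fix a basis of $\F_{p^r}$ over $\F_p$. For $\gamma\in\F_{p^r}$ and
$1\leq i\leq n$, let $u_i(\gamma)\in\{0,\ldots,p-1\}^r$ be the vector
of coordinates of $\gamma^{i-1}$. For every set
$I\subseteq\{1,\ldots,n\}$ of size at most $k$, define a substitution
$\sigma_{I,\gamma}$ by
\[ \sigma_{I,\gamma}(X_i)=
   \begin{cases}
     X_i & \text{if } i\in I,\\
     s^{u_i(\gamma)} & \text{otherwise.}
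   \end{cases} \]
There are at most $(n+1)^kp^r$ such substitutions, and each of them
leaves at most $r+k$ variables.

\begin{theorem}\label{thm:faithful}
  Let $f_1,\ldots,f_m\in\F[X_1,\ldots,X_n]$ be nonzero $t$-sparse
  polynomials of degree at most $d$. Let $T_1,\ldots,T_M$ be products
  of the $f_j$, of transcendence degree at most $k$ over $\F$. Then
  one of the substitutions $\sigma_{I,\gamma}$ is injective on the
  algebra $\F[T_1,\ldots,T_M]$.
\end{theorem}

The family of substitutions depends neither on $M$ nor on the
exponents in the products.

\begin{proof}
  Let $\kappa\leq k$ be the transcendence degree. The case $\kappa=0$
  is trivial. Otherwise, we may assume that $T_1,\ldots,T_\kappa$ are
  algebraically independent. Complete them to a transcendence basis of
  $\F(X_1,\ldots,X_n)$ by adding $n-\kappa$ of the variables. Call
  these variables $x$, call the remaining $\kappa$ variables $y$, and
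  let $I$ be the set of indices of $y$. Then $T_1,\ldots,T_\kappa$ are
  algebraically independent over $\F(x)$.

  In Theorem~\ref{thm:products} there are at most $m^k$ sets $S_J$,
  each of size at most $(t+1)^{k(p-1)e}$. Take $\mu,\mu'\in S_J$ which
  are incongruent modulo $q$. Write $\mu-\mu'=p^a\omega$, where $a<e$
  and the integer vector $\omega$ is nonzero modulo $p$. For
  $u=(u_i(\gamma))_{i\notin I}$, we have
  $u(\mu)-u(\mu')=p^au(\omega)$. Modulo $p$, the vector $u(\omega)$ is
  the vector of coordinates of
  \[ \sum_{i\notin I}\omega_i\gamma^{i-1}. \]
  This sum vanishes for at most $n-1$ values of $\gamma$. For all
  other values, $u(\mu)\not\equiv u(\mu')\pmod q$. By~(\ref{eq:r}),
  there is thus a $\gamma$ for which $u$ separates all the $S_J$. Let
  $\sigma=\sigma_{I,\gamma}$. By Theorem~\ref{thm:products}, the
  polynomials $\sigma(T_1),\ldots,\sigma(T_\kappa)$ are algebraically
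  independent.

  Finally, let $F\in\F[T_1,\ldots,T_M]$ be nonzero. It is algebraic
  over $\F(T_1,\ldots,T_\kappa)$, so there is a relation
  $\sum_iQ_i(T_1,\ldots,T_\kappa)F^i=0$ with polynomials $Q_i$ and
  $Q_0\neq0$. If $\sigma(F)$ were zero, we would get
  $Q_0(\sigma(T_1),\ldots,\sigma(T_\kappa))=0$, a contradiction.
\end{proof}

\section{Algorithms for identity testing}\label{sec:pit}

A \emph{hitting set} for a class of polynomials is a set of points at
which no nonzero member of the class vanishes identically. It yields a
blackbox algorithm: evaluate the input at each point. As usual over
small fields, the points may have their coordinates in an extension
field.

\subsection{Blackbox algorithms}

\begin{theorem}\label{thm:hitting}
  For every prime $p$ and all positive integers $n,m,t,d,k,\Delta$,
  there is a set $H\subseteq\overline{\F}_p^{\,n}$ with the following
  property. Let $\F$ be any field of characteristic $p$, and let
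  $T_1,\ldots,T_M$ be as in Theorem~\ref{thm:faithful}. Then every
  nonzero $F\in\F[T_1,\ldots,T_M]$ of degree at most $\Delta$ in
  $X_1,\ldots,X_n$ is nonzero at some point of $H$.

  With $r$ as in~(\ref{eq:r}), we have
  $|H|\leq(n+1)^k\,p^r\,(p\Delta)^{r+k}$, and $H$ can be constructed
  deterministically in time polynomial in this bound. If $N\geq2$ is
  an upper bound on $n,m,t,d$ and $\Delta$, this bound is
  $N^{O(pk^2\log^2N)}$.
\end{theorem}

\begin{proof}
  Let $B$ be a set of $p\Delta$ elements in the smallest finite field
  of characteristic $p$ which is large enough. Let $H$ consist of the
  points
  $(\sigma_{I,\gamma}(X_1),\ldots,\sigma_{I,\gamma}(X_n))$, for all
  $I$ and $\gamma$, as the variables $s_1,\ldots,s_r$ and
  $(X_i)_{i\in I}$ range over $B$. By Theorem~\ref{thm:faithful}, some
  $\sigma_{I,\gamma}(F)$ is nonzero. Its degree in each variable is at
  most $(p-1)\Delta<|B|$, so it does not vanish on the whole grid. The
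  two finite fields which we use are small enough to be built by
  exhaustive search.

  For the last statement, we have $e\leq k\log_pN+1=O(k\log N)$. The
  minimality of $r$ then gives $r\log p=O(pk^2\log^2N)$, and the
  estimate follows.
\end{proof}

The $k$ summands of~(\ref{eq:sps}) have transcendence degree at most
$k$. We thus obtain the result announced in the introduction.

\begin{corollary}\label{cor:depth4}
  In characteristic $p$, the polynomials of the form~(\ref{eq:sps})
  with $n,m,t,d,\deg F\leq N$ have an explicit hitting set of size
  $N^{O(pk^2\log^2N)}$.
\end{corollary}

In particular, for fixed $p$, the equality of two products of sparse
polynomials can be tested in deterministic quasi-polynomial time, with
only blackbox access to the two products. The factors can also be
replaced by sums of powers of sparse polynomials, which gives a class
of circuits of depth six.

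\begin{corollary}
  Fix $p$. Consider the polynomials of the form~(\ref{eq:sps}) with
  $n,m,d,\deg F\leq N$, in which each $f_j$ is a sum of at most $N$
  powers, with exponents at most $N$, of $N$-sparse polynomials. They
  have an explicit hitting set of size $N^{O(k^2\log^3N)}$.
\end{corollary}

\begin{proof}
  By Lemma~\ref{lem:power}, each $f_j$ has $t=N^{O(\log N)}$
  monomials. So $r=O(k^2\log^3N)$ in~(\ref{eq:r}), and we apply
  Theorem~\ref{thm:hitting}.
\end{proof}

In characteristic zero, we obtain the following partial result.

\begin{corollary}\label{cor:integers}
  Let $p$ be a prime. There is an explicit set of
  $N^{O(pk^2\log^2N)}$ integer points which hits every polynomial $F$
  satisfying these conditions: $F$ has the form~(\ref{eq:sps}) over
  $\Z$, we have $n,m,t,d,\deg F\leq N$, and some coefficient of $F$ is
  not divisible by $p$.
\end{corollary}

\begin{proof}
  Reduce~(\ref{eq:sps}) modulo $p$ and discard the summands which
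  vanish. By Theorem~\ref{thm:faithful}, some $\sigma_{I,\gamma}(F)$
  is nonzero modulo $p$, and hence nonzero over $\Z$. Use the
  construction of Theorem~\ref{thm:hitting} with
  $B=\{1,\ldots,pN\}\subseteq\Z$.
\end{proof}

\subsection{A whitebox test for algebraic independence}

\begin{proposition}
  Fix $p$. Let $T_1,\ldots,T_k$ be given as products of $t$-sparse
  polynomials $f_1,\ldots,f_m\in\F[X_1,\ldots,X_n]$. Suppose that
  $k,n,m,t$ and the degrees of the $f_j$ and $T_i$ are at most $N$.
  Then one can decide deterministically whether $T_1,\ldots,T_k$ are
  algebraically independent, with $N^{O(k^3\log^2N)}$ operations in
  $\F$.
\end{proposition}

\begin{proof}
  A substitution preserves algebraic dependence. By
  Theorem~\ref{thm:faithful}, the $T_i$ are therefore independent if
  and only if their images under some $\sigma_{I,\gamma}$ are
  independent. These images are polynomials in at most $r+k$
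  variables, of degree at most $D=prN=N^{O(1)}$. We use the following
  consequence of Perron's theorem~\cite{BMS13}: $k$ algebraically
  dependent polynomials of degree at most $D$, in any number of
  variables, have a nonzero annihilating polynomial of degree at most
  $D^k$. The existence of such a polynomial is decided by a linear
  system of size $D^{O(k(r+k))}$, and $r=O(k^2\log^2N)$.
\end{proof}

\section{A linear form with small support}\label{sec:form}

We now prove Theorem~\ref{thm:form}. The linear form that we construct
plays the role of the residue of the system $h_l=z_l$. It is obtained
from the product of the $(q-1)$-st powers of the equations, an element
which is familiar from Fedder's criterion~\cite{Fed83}. Only
elementary commutative algebra is needed.

We keep the notation of the theorem, and put
\[ \mathcal R=K[Y_1^{\pm1},Y_2,\ldots,Y_\kappa],\qquad
   g_l=h_l-z_l\in\mathcal R,\qquad
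   \mathfrak a=(g_1^q,\ldots,g_\kappa^q)\subseteq\mathcal R. \]
Thus $U=(g_1\cdots g_\kappa)^{q-1}$.

\begin{lemma}\label{lem:field}
  The extension $E/K$ is finite, and the substitution $Y=\eta$ induces
  an isomorphism $\mathcal R/(g_1,\ldots,g_\kappa)\simeq E$. Moreover,
  $U\notin\mathfrak a$.
\end{lemma}

\begin{proof}
  Both $K$ and $E$ have transcendence degree $\kappa$ over $\F(x)$,
  and $E$ is finitely generated. So $E/K$ is finite.

  Let $\mathcal A=\F(x)[z_1,\ldots,z_\kappa]$. This is a polynomial
  ring with fraction field $K$. Eliminating the $z_l$ by means of the
  equations $g_l=0$ shows that
  \[ \mathcal A[Y_1^{\pm1},Y_2,\ldots,Y_\kappa]/(g_1,\ldots,g_\kappa)
     \ \simeq\ \F(x)[\eta_1^{\pm1},\eta_2,\ldots,\eta_\kappa]. \]
  Now invert the nonzero elements of $\mathcal A$. The left side
  becomes $\mathcal R/(g_1,\ldots,g_\kappa)$, and the right side
  becomes the subring $K[\eta_1^{\pm1},\eta_2,\ldots,\eta_\kappa]$ of
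  $E$. As $E/K$ is finite, this subring is a field, and so it is equal
  to $E$.

  Consequently $\mathfrak m=(g_1,\ldots,g_\kappa)$ is a maximal ideal
  of $\mathcal R$. The local ring $\mathcal R_{\mathfrak m}$ is
  regular of dimension $\kappa$, so the $g_l$ form a regular system of
  parameters. By Cohen's structure theorem, its completion is a ring
  of formal power series in $g_1,\ldots,g_\kappa$ over a field. In
  that ring, the monomial $(g_1\cdots g_\kappa)^{q-1}$ does not belong
  to the ideal generated by the $g_l^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:form}]
  Let $\mathcal R_0=K_0[Y_1^{\pm1},Y_2,\ldots,Y_\kappa]$. Since the
  characteristic is $p$, each $g_l^q$ belongs to $\mathcal R_0$. Let
  $\mathfrak a_0$ be the ideal which these elements generate in
  $\mathcal R_0$. We have
  \[ \mathcal R=\bigoplus_\mu x^\mu\mathcal R_0,\qquad
     \mathfrak a=\bigoplus_\mu x^\mu\mathfrak a_0, \]
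  where $\mu$ ranges over $\{0,\ldots,q-1\}^\nu$. Write
  $U=\sum_\mu x^\mu U_\mu$ with $U_\mu\in\mathcal R_0$. By
  Lemma~\ref{lem:field}, some $U_{\mu_0}$ is not in $\mathfrak a_0$.
  Choose a $K_0$-linear map $\Lambda_0:\mathcal R_0\to K_0$ which
  vanishes on $\mathfrak a_0$ but not at $U_{\mu_0}$. Extend it by
  scalars to the $K$-linear map
  \[ \Lambda:\mathcal R\longrightarrow K,\qquad
     \Lambda\Bigl(\sum_\mu x^\mu G_\mu\Bigr)=\sum_\mu x^\mu\Lambda_0(G_\mu). \]
  Then $\Lambda$ vanishes on $\mathfrak a$. Moreover
  $\Lambda(U)\neq0$, because the $x^\mu$ are linearly independent over
  $K_0$.

  Each product $g_lU$ lies in $\mathfrak a$. So the map
  $G\mapsto\Lambda(GU)$ vanishes on the ideal $(g_1,\ldots,g_\kappa)$.
  By Lemma~\ref{lem:field}, it induces a $K$-linear map
  $\lambda:E\to K$, and $\lambda(1)=\Lambda(U)\neq0$.

  Finally, $Y_1^jU$ is a sum of terms $x^\mu G$ with $\mu\in S$ and
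  $G\in L[Y_1^{\pm1},Y_2,\ldots,Y_\kappa]\subseteq\mathcal R_0$. Each
  of them satisfies $\Lambda(x^\mu G)=x^\mu\Lambda_0(G)\in x^\mu K_0$.
  Hence $\lambda(\eta_1^j)=\Lambda(Y_1^jU)$ belongs to $V_S$.
\end{proof}

\section{Limits of the method}\label{sec:limits}

The size of our hitting set is governed by the size of the sets
$A^{(q)}$. The following standard computation shows that these sets
really are of quasi-polynomial size for fixed $p$, and of exponential
size for large $p$.

\begin{proposition}
  In characteristic $p$, the polynomial $(x_1+\cdots+x_t)^{q-1}$ has
  exactly $\binom{t+p-2}{p-1}^e$ monomials, and their exponent vectors
  are pairwise incongruent modulo $q$.
\end{proposition}

\begin{proof}
  The polynomial is equal to
  $\prod_{i<e}(x_1^{p^i}+\cdots+x_t^{p^i})^{p-1}$. No multinomial
  coefficient of order $p-1$ is divisible by $p$, so each factor has
  $\binom{t+p-2}{p-1}$ monomials. The monomial chosen in the $i$-th
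  factor can be read from the $i$-th digits, in base $p$, of the
  exponents in the product. All of these exponents are less than $q$.
\end{proof}

When $p>t$, this number is at least $2^{t-1}$, and
Corollary~\ref{cor:depth4} is no longer useful.
Corollary~\ref{cor:integers} does not settle the problem over $\Z$
either, since the coefficients of a nonzero $F$ may all be divisible
by every small prime. However, the reduction from products to $\kappa$
factors in the proof of Theorem~\ref{thm:products} does not use the
characteristic. What is missing in characteristic zero is a way of
excluding poles for the solutions of $\kappa$ sparse equations.

\begin{open*}
  For constant $k$, do the polynomials of the form~(\ref{eq:sps}) have
  explicit hitting sets of quasi-polynomial size in characteristic
  zero?
\end{open*}

\end{document}
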